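\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\dfs}{\textsf{DFS}}
\newcommand{\route}{\textsf{Route}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\inc}{\mathit{inc}}

\title{An Almost Optimal Algorithm for Batch-Dynamic DFS Tree\\ in Undirected Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A depth first search (DFS) tree of an undirected graph with $n$ vertices takes only $n$ words to write down, yet it must be consistent with every one of the $m$ edges. We ask how fast such a tree can be produced when edges are both inserted and deleted, and prove the following.
\begin{quote}
Against an oblivious adversary, edge insertions and deletions can be processed in $n^{o(1)}$ expected amortized time each, so that at any moment a DFS tree with any given root can be reported in $n^{1+o(1)}$ time.
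\end{quote}
A batch of $k$ updates followed by a report therefore costs $(n+k)\,n^{o(1)}$, which is within a subpolynomial factor of the time needed to read the batch and write the tree. The best previous fully dynamic bound is $O(\sqrt{mn\log n})$ per update, by Baswana, Gupta and Tulsyan~\cite{BGT}. An $O(n+k)$ bound was obtained by Chen, Duan, Wang, Zhang and Zhang~\cite{CDWZZ}, for one batch of insertions into a fixed preprocessed graph.

Our main tool is a long path in an expander that repairs itself under edge deletions while keeping almost all of its vertices in the same order. Contracting such paths sparsifies the graph for the purpose of DFS.
\end{abstract}

\section{Introduction}

A rooted spanning tree of an undirected graph is a DFS tree if every edge of the graph joins a vertex to one of its ancestors. Since the work of Tarjan~\cite{Tarjan}, this property has been the starting point of many linear time graph algorithms.

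For a number of the problems that DFS solves, such as connectivity and biconnectivity, a dynamic algorithm need not pay for the density of the graph. Sparsification~\cite{EGIN} replaces the graph by a certificate with $O(n)$ edges. This does not directly apply to DFS itself, because a DFS tree of a subgraph can be invalidated by any omitted edge. Indeed, the known bounds for fully dynamic DFS are at least linear in $n$ for each single update. After $n$ updates, they promise nothing better than recomputation in $O(m+n)$ time.

The only obvious costs, however, are reading the updates and writing the tree. {\bf\em Can a DFS tree be reported after every batch of $k$ insertions and deletions in time close to $n+k$?} We show that it can.

\subsection{Previous works on dynamic DFS}

The first results bound the total time for updates of one kind. In directed acyclic graphs, insertions take $O(mn)$ total time~\cite{FGN} and deletions take $O(mn\log n)$ expected total time~\cite{BC}. In undirected graphs, insertions take $O(n^2)$ total time~\cite{BK}.

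Baswana, Chaudhury, Choudhary and Khan~\cite{BCCK} gave the first nontrivial fully dynamic algorithm for undirected graphs. They report a DFS tree after a batch of $k$ updates in $\tilde O(nk)$ time, and deduce a worst case update time of $\tilde O(\sqrt{mn})$. The logarithmic factors were reduced by Nakamura and Sadakane~\cite{NS} and by Baswana, Gupta and Tulsyan~\cite{BGT}. The latter obtain $O(n(k+\log n)\log n)$ for a batch and $O(\sqrt{mn\log n})$ per update.

For insertions alone, Chen, Duan, Wang, Zhang and Zhang~\cite{CDWZZ} replaced the product $nk$ by a sum. After $O(\min\{m\log n,n^2\})$ preprocessing, they handle one batch of $k$ insertions in $O(n+k)$ time. For an online sequence this gives $O(n)$ time per insertion.

\subsection{Our results}

Graphs are simple and have a fixed set of $n$ vertices. For a disconnected graph, ``DFS tree'' means DFS forest. We write $G+U$ for the graph $G$ after a set $U$ of edge insertions and deletions. Our first theorem extends the additive bound of~\cite{CDWZZ} to deletions.

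\begin{theorem}\label{thm:batch}
A graph $G$ can be preprocessed in $(m+n)\,n^{o(1)}$ time so that, for any set $U$ of $k$ edge insertions and deletions chosen independently of the random bits, a DFS tree of $G+U$ with any given root is reported in $(n+k)\,n^{o(1)}$ expected time. The answer is correct with high probability.
\end{theorem}

Our main theorem keeps this bound when the updates accumulate.

\begin{theorem}[\textbf{Fully dynamic DFS tree}]\label{thm:main}
After $(m+n)\,n^{o(1)}$ preprocessing, an online sequence of edge insertions and deletions, of polynomial length and chosen by an oblivious adversary, can be handled as follows. For every $k$, the first $k$ updates take $(n+k)\,n^{o(1)}$ expected total time. At any moment, a DFS tree with any given root can be reported in $n^{1+o(1)}$ time. With high probability all reports are correct.
\end{theorem}

The $n^{o(1)}$ factors are $\exp(\log^{62/63+o(1)}n)$. A vertex update amounts to fewer than $n$ edge updates. So in the model of~\cite{BCCK}, where a tree is output after every edge or vertex update, we obtain $n^{1+o(1)}$ amortized time at every density. Note that the bounds of~\cite{BCCK,NS,BGT,CDWZZ} are deterministic and worst case, whereas Theorem~\ref{thm:main} is randomized and amortized and needs an oblivious adversary. We do not know how to remove these restrictions.

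\paragraph{The approach.}
Suppose that an ordered set of vertices can be traversed from any entry to any exit, following its order except at a few vertices. We may then contract the set. When the search backtracks, all it needs for each neighbor of the set is the last adjacent vertex in the order. We show that such sets exist in any dense graph, and contract until $n^{1+o(1)}$ edges remain.

The difficulty is to keep the order stable. If a deletion breaks a path, then reversing or exchanging long pieces changes the last adjacent vertex for too many neighbors. A detour through other paths breaks those paths in turn. We instead thread the path through a random sample of an expander, so that each block of consecutive sampled vertices spans an expander of its own. To repair breaks, the path gives up its first block and uses it for short detours. Removing a prefix creates no new break.

Several ingredients are borrowed. Our traversal rests on the components property of~\cite{BCCK}. Repeated contraction of expanders is in the spirit of the expander hierarchy~\cite{GRST}, and rebuilding on geometric time scales is standard (see, e.g.,~\cite{KMP}). Joining paths through random vertex sets is the reservoir method of extremal graph theory~\cite{RRS,LMS}. It is known that vertex sampling preserves expansion~\cite{CKL,AKY,FHMV}, and we prove the variant we need. Hiding a chosen edge from an oblivious adversary follows work on dynamic matching~\cite{BGS}.

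\subsection{Organization of the paper}

Section~\ref{sec:prelim} lists notation and cited tools. Section~\ref{sec:report} states the guarantee of the self-repairing path (Lemma~\ref{lem:cluster}) and shows how to report a DFS tree from a sequence of contractions. Section~\ref{sec:update} builds and maintains that sequence, and proves both theorems. Section~\ref{sec:cluster} proves Lemma~\ref{lem:cluster}.

\section{Preliminaries}\label{sec:prelim}

We assume that $n$ is large and use the following notation.
\begin{itemize}
\item $\sigma=\exp(\Theta(\log^{20/21}n\,\log\log n))$ is the overhead in Lemma~\ref{lem:oracle} below.
\item $f\lesssim g$ means $f\le\sigma^{O(1)}g$, with an absolute constant in the exponent.
\item $\rho=\lfloor(\log n/\log\sigma)^{1/3}\rfloor$ and $K=n^{1/\rho}$. Thus $\rho\to\infty$ and $\sigma^{\rho^2}\le K=n^{o(1)}$.
\item $\phi=c_0/\log^7n$ for a small constant $c_0>0$.
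\item A graph with positive integer weights $w(v)\ge\deg(v)$ is \emph{$\psi$-expanding} if at least $\psi\min\{w(Y),w(V\setminus Y)\}$ edges leave every vertex set $Y$.
\end{itemize}
``With high probability'' means with probability $1-n^{-C}$ for a constant $C$ of our choice. We rely on polynomially many such events and assume that they all hold. The algorithm is stopped if it cannot proceed or if an operation exceeds a fixed polynomial time. Failures then contribute a negligible amount to all expectations.

\begin{lemma}[Expander decomposition and pruning~\cite{SW}]\label{lem:SW}
Let the weights be polynomially bounded.
\begin{enumerate}[(a)]
\item In $\tilde O(w(V)/\psi)$ time one can, with high probability, partition a graph into $\psi$-expanding induced subgraphs with $O(\psi\,w(V)\log^3n)$ edges between them.
\item Let a $\psi$-expanding graph undergo at most $\psi\,w(V)/20$ online edge deletions. A deterministic algorithm maintains a growing set of \emph{pruned} vertices, of weight $O(i/\psi)$ after $i$ deletions, such that the graph on the other vertices is $\psi/12$-expanding. It takes $\tilde O(w(V))$ time to initialize and $\tilde O(i/\psi^2)$ time for $i$ deletions.
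\end{enumerate}
\end{lemma}
These are Theorems 1.2 and 1.3 of~\cite{SW}, applied after padding the degree of each $v$ with loops to $w(v)$ and to $2w(v)$, respectively.

\begin{lemma}[Dynamic short paths~\cite{KMP}]\label{lem:oracle}
For a graph with at most $n$ vertices, there is a deterministic data structure that takes $\sigma$ time per edge to initialize and $\sigma$ time per edge deletion. Given two connected vertices, it returns a path between them whose length is at most $\sigma$ times their distance, in $\sigma$ time per edge of the path.
\end{lemma}

\begin{lemma}[Matrix Bernstein inequality~\cite{Tropp}]\label{lem:matrix}
Let $\mathbf S$ be a sum of independent random positive semidefinite matrices of dimension at most $n$ and norm at most $R$, with $\|\E\mathbf S\|\le p$. For $0<\varepsilon\le1$, we have $\Pr[\|\mathbf S-\E\mathbf S\|>\varepsilon p]\le2n\exp(-\varepsilon^2p/(3R))$.
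\end{lemma}

\section{Reporting a DFS tree}\label{sec:report}

\subsection{Hosts and clusters}

A \emph{host} is a simple bipartite graph $X$ with sides $A,B$ and at least one edge, together with integers $K\le d\le\Delta\le2n$, such that:
\begin{itemize}
\item with weights $w=\Delta$ on $A$ and $w=d$ on $B$, the graph $X$ is $12\phi$-expanding (in particular, the weights bound the degrees);
\item the edges at each vertex $v$ are partitioned into \emph{ports} of at most $w(v)/K$ edges each.
\end{itemize}
A simple path is \emph{proper} if at each inner vertex its two edges lie in different ports.

When edges of a host are deleted, we run Lemma~\ref{lem:SW}(b) and call the remaining graph the current \emph{state}. Every state is $\phi$-expanding. The host is \emph{retired} once the number of deletions exceeds $c_1\phi|E(X)|$. Here the constant $c_1$ is small enough that, until then, the pruned weight is at most $|E(X)|/2$. Hence each state contains at least half of $A$.

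By expansion, a vertex of $B$ has at least $\phi d$ neighbors in $X$. So $|A|\ge\phi d$, and each state contains at least two vertices of $A$. Applying expansion to single vertices again gives
\begin{equation}\label{eq:deg}
\deg(v)\ge\phi\,w(v)\ \text{ in every state},\qquad |A|\ge\phi d,\qquad|B|\ge\phi\Delta .
\end{equation}

The following lemma is the technical core of the paper. We prove it in Section~\ref{sec:cluster}.

\begin{lemma}\label{lem:cluster}
Let a host $X$ undergo a sequence of edge deletions that is fixed in advance and revealed online. A randomized algorithm maintains a list of vertices of the current state, called the \emph{members} of a \emph{cluster}. After its construction, the list is modified only by \emph{changes}. A change either moves one member within the list or \emph{releases} it for good. Each member undergoes at most two changes, and all members are released when the host is retired. The following hold, parts (i) and (iii) with high probability.
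\begin{enumerate}[(i)]
\item The construction takes time $\lesssim|E(X)|$. Initially there are at least $\sqrt K$ members on each side, and $\gtrsim|A|$ members in $A$.
\item There is a $\beta\lesssim1$ such that, for each $i$, the time spent on the first $i$ deletions plus $\Delta$ times the number of resulting changes has expectation at most $\beta(i+|V(X)|)$.
\item In each state the members induce a connected graph with at least two vertices. Given distinct members $a,b$ and at most one forbidden port at each, in time $\lesssim|V(X)|$ one can find a proper path from $a$ to $b$ in this graph that avoids the forbidden ports, and a set $I$ of members with $\Delta|I|\lesssim|V(X)|$, such that all members outside $I$ lie on the path in list order.
\end{enumerate}
\end{lemma}

\subsection{A tower of contractions}

Our data structure is a \emph{tower} of simple graphs $G=G_0,G_1,\dots,G_J$ with $J\lesssim1$. \emph{Stage} $j$ consists of vertex-disjoint hosts, which are subgraphs of $G_j$ when the stage is built, and one cluster in each host. At all times, $G_{j+1}$ is obtained from $G_j$ by contracting each of these clusters and discarding loops and parallel edges.

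We call the vertices of these graphs \emph{nodes}. A node $x$ is an original vertex or a cluster, and represents a set $V(x)$ of original vertices. Nodes that become empty are ignored. The lists of the nested clusters define a linear order on $V(x)$. Clusters never gain members, so a member released by stage $j$ becomes a node of its own in all of $G_{j+1},\dots,G_J$.

For each direction $(x,y)$ of each edge of $G_j$ we store a \emph{witness}. This is an edge $(u,v)$ of $G$ with $v\in V(y)$, where $u$ is the last vertex of $V(x)$ adjacent to $V(y)$.

\begin{lemma}\label{lem:tower}
Given the clusters of stage $j$, the graph $G_{j+1}$ and its witnesses can be built in time $\lesssim n+|E(G_j)|$. The tower can be maintained with one \emph{elementary operation} per update of $G$, and with $2\deg_{G_j}(z)$ elementary operations per change of a member $z$ of stage $j$. An elementary operation takes time $\lesssim1$ and affects at most one edge of each graph.
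\end{lemma}
\begin{proof}
Store the lists as balanced trees. Two vertices of $V(x)$ are then compared in $O(J+\log n)$ time, at the lowest cluster that contains both. Each directed edge $(x,y)$ of $G_{j+1}$ stores its preimages in $G_j$ in a search tree, ordered by the first vertices of their witnesses. It inherits the witness of the last preimage, and it exists exactly when it has a preimage.

An elementary operation enters one edge into the trees of its image, or withdraws it, and propagates the effect to the successive images. To change $z$, withdraw all edges of $G_j$ at $z$, modify the list, and enter the edges again. While they are withdrawn, no witness above level $j$ has an end in $V(z)$. So all search trees remain sorted.
\end{proof}

When a stage is built, each host edge $xy$ receives a permanent \emph{anchor}, namely one of its two current witnesses. If $x$ is a cluster, two host edges at $x$ share a port when their anchors end in the same member of $x$. If $x$ is an original vertex, each edge is its own port.

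A host edge $xy$ is \emph{spoiled} once its anchor is deleted from $G$ or no longer joins $V(x)$ to $V(y)$. Until then, each end of the anchor stays in the same member. For a parameter $\Lambda$ fixed in Section~\ref{sec:update}, we keep two invariants.
\begin{enumerate}
\item[(I1)] No current state of a host contains a spoiled edge.
\item[(I2)] A member of stage $j$, in a host with parameter $\Delta$, has degree at most $\Lambda\Delta$ in $G_j$.
\end{enumerate}
By (I1), Lemma~\ref{lem:cluster}(iii) and induction on the level, every set $V(x)$ is connected in $G$.

A release creates edges on higher levels, which makes later releases more expensive. The next lemma shows that this effect does not compound.

\begin{lemma}\label{lem:token}
Consider consecutive graphs $G_{j_0},\dots,G_{j_1}$ over a period in which the stages between them are not rebuilt. In each graph, call the nodes and edges present at the start \emph{old}. Suppose that at most $u$ edges are inserted into $G_{j_0}$, and that the degrees at the start of the members released by these stages sum to at most $W$. Put $N=u+W$. Then for $j_0\le j\le j_1$:
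\begin{enumerate}[(a)]
\item $G_j$ never has more than $N$ edges that are not old;
\item $\sum_x\inc(x)\le2N$, where $x$ ranges over the old nodes of $G_j$, and $\inc(x)$ is the largest number of non-old edges that $x$ has at any one time.
\end{enumerate}
\end{lemma}
\begin{proof}
Call each edge inserted into $G_{j_0}$, and each old edge at a released member, a \emph{token}. There are at most $N$ tokens. A token is a pair of nodes on some level. Under the current contractions it has an image on that level and on each higher one.

We claim that every non-old edge is the image of a token. This is clear on level $j_0$. An edge of $G_{j+1}$ is the image of an edge $e$ of $G_j$. If $e$ is not the image of a token, then $e$ is old and stage $j$ has released neither of its ends. Its image is then the same as at the start. This proves the claim and (a).

A node that is not old in its graph is never contracted. So on each level, an end of a token has only one possible old image. Each token is therefore incident to at most two old nodes of $G_j$ over the whole period, which gives (b).
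\end{proof}

\subsection{The traversal}

The procedure $\route(x,u,v)$ returns a simple path of $G$ from $u$ to $v$ inside $V(x)$. It requires that $x=u=v$ is an original vertex, or that $x$ is a cluster and $u,v$ lie in different members of $x$.

\begin{algorithm}[H]
\caption{$\route(x,u,v)$}
\lIf{$x$ is an original vertex}{\Return the one-vertex path $x$}
Let $a$ and $b$ be the members of $x$ that contain $u$ and $v$\;
If $a$ is a cluster, forbid the port of its member containing $u$, and do likewise for $b$ and $v$\;
Get a path $z_1=a,\dots,z_t=b$ and a set $I$ from Lemma~\ref{lem:cluster}(iii), and flag the members in $I$\;
Put $u_1=u$ and $v_t=v$, and let $(v_i,u_{i+1})$ be the anchor of $z_iz_{i+1}$\;
\Return the concatenation of $\route(z_i,u_i,v_i)$ for $i=1,\dots,t$\;
\end{algorithm}

The path $z_1,\dots,z_t$ is proper and avoids the forbidden ports. So all recursive calls meet the requirement.

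\begin{algorithm}[H]
\caption{$\dfs(v)$}
Let $x$ be the node of $G_J$ that contains $v$\;
If $x$ is a cluster, pick a vertex $v'$ in another member of $x$, and otherwise put $v'=v$\;
Let $P=\route(x,v,v')$, mark its vertices visited, and add $P$ to the tree\;
Release all members flagged during this call of \route\;
\For{each edge $(y,z)$ of $G_J$ with $V(y)\subseteq P$}{add $u'$ to the list $L(u)$, where $(u,u')$ is the witness of $(y,z)$\;}
\For{$u\in P$, from last to first}{
\For{$u'\in L(u)$}{
\lIf{$u'$ is unvisited}{make $u'$ a child of $u$ and call $\dfs(u')$}}}
\end{algorithm}

To report a tree, we start with empty lists $L(\cdot)$ and call $\dfs$ at the given root, and then at any vertex that is still unvisited. The releases are applied only to the tower. The algorithms of Lemma~\ref{lem:cluster} are not told about them, and we undo them when the report is complete.

\begin{theorem}\label{thm:report}
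Under (I1) and (I2), this procedure reports a DFS tree in time $\lesssim\Lambda n+|E(G_J)|$.
\end{theorem}
\begin{proof}
Suppose that $\route$ is called on a node $x$. After the releases, what remains of $V(x)$ lies on $P$ in its stored order. This follows from Lemma~\ref{lem:cluster}(iii) by induction on the level. A released member on which $\route$ was not called is unvisited, and nothing inside it has been modified. So each node of $G_J$ is either entirely visited, or entirely unvisited and unmodified. In the second case it is connected, and Lemma~\ref{lem:cluster}(iii) still applies to all clusters inside it. Also, each cluster is routed at most once.

We show by induction that $\dfs(v)$ builds a DFS tree, rooted at $v$, of the component $C$ of $v$ in the unvisited graph. Let $C'$ be a component of $C-P$, and let $u$ be the last vertex of $P$ adjacent to $C'$. After the releases, $C'$ is a union of nodes of $G_J$. Let $z$ be one of them that is adjacent to $u$, and let $y$ be the node containing $u$. Since $V(y)$ lies on $P$ in order, the witness of $(y,z)$ starts at $u$. Thus $L(u)$ contains a vertex of $C'$, and the list of no later vertex of $P$ does. By induction, a DFS tree of $C'$ is hung below $u$. All neighbors of $C'$ on $P$ are ancestors of $u$ or $u$ itself, so the result is a DFS tree of $C$.

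The hosts of one stage are disjoint, so $\sum_X|V(X)|\le Jn$. All calls of $\route$ therefore take time $\lesssim n$. By (I2), the degrees of the released members at the start of the report sum to $W\lesssim\Lambda n$. Apply Lemma~\ref{lem:token} to the whole tower, with $u=0$. By (b), all releases together take $O(JW)$ elementary operations. By (a), $G_J$ ends with at most $W$ additional edges. The edges at a visited node $y$ are scanned once. Afterwards $y$ stays fixed and other nodes only split, so its degree does not decrease. The lists thus have total length at most $2(|E(G_J)|+W)$.
\end{proof}

\section{Handling batch updates}\label{sec:update}

It remains to keep $G_J$ sparse. We group the stages into at most $\rho$ consecutive \emph{modules}. All stages of a module are built at the same time. The lowest graph of a module is its \emph{input}, and the highest is its \emph{output}. A module will have at most $S\lesssim1$ stages, where $S$ does not depend on $\Lambda$. We set
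\[
\Lambda=1+4(1+\beta S)^{2\rho}=\sigma^{O(\rho)},\qquad m^*=2Kn\,(1+\Lambda\rho S/\phi)=nK^{O(1)}.
\]

\subsection{Building a module}

\begin{lemma}\label{lem:build}
On top of at most $\rho-1$ modules that satisfy (I1) and (I2), a new module can be built that satisfies them too and whose output has at most $m^*$ edges. The time is $\lesssim n$ plus the number of input edges. In each new host, the degree of a node $x$ in its graph $G_j$ is initially at most $w(x)$.
\end{lemma}
\begin{proof}
Put $p(x)=1$ for an original vertex, and $p(x)=\Lambda\Delta$ for a cluster whose host has parameter $\Delta$. The edges of one port of a cluster lead to distinct nodes, so they come from distinct edges at one member. By (I2), a port of $x$ thus has at most $p(x)$ edges. By \eqref{eq:deg}, the parameters $\Delta$ of one stage sum to at most $n/\phi$. Hence $K\sum_xp(x)\le m^*/2$ on every level.

Give the input nodes \emph{rank} $0$. Give each new cluster a rank one larger than the highest rank in its host. In our hosts all nodes on one side will have equal rank. By Lemma~\ref{lem:cluster}(i), a cluster of rank $r$ then contains at least $K^{r/2}$ input nodes, so $r\le2\rho$.

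While the top graph has $M>m^*$ edges, add a stage as follows. Call a node $x$ eligible if its degree is at least $Kp(x)$. At least $M/2$ edges have two eligible ends. Greedily split the eligible nodes into two sides so that at least $M/4$ edges cross. Let $w(x)$ be the degree of $x$ in the top graph, rounded up to a power of two. The pair $(w(x),\text{rank of }x)$ takes $O(\log^2n)$ values. Keep the nodes of one value on each side, so that $\Omega(M/\log^4n)$ crossing edges remain.

This bipartite graph has total weight at most $4M$. Apply Lemma~\ref{lem:SW}(a) to it with $\psi=12\phi$. For small $c_0$, at least half of its edges lie inside the parts. Each part with an edge is a host, with $A$ the side of larger weight, since ports have size at most $p(x)\le w(x)/K$. Build a cluster in each host using fresh random bits. All these clusters have the same rank, which we call the rank of the stage.

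To count the stages, let $\Phi$ be the sum of $4\rho+1-\mathrm{rank}(x)-\mathrm{rank}(y)$ over the edges $xy$ of the top graph. Then $M\le\Phi\le(4\rho+1)M$. By Lemma~\ref{lem:cluster}(i) and \eqref{eq:deg}, $\gtrsim M$ edges have an end in a new cluster. Each of them disappears or has its term decreased, and no term increases. So each stage removes a fraction $\gtrsim1$ of $\Phi$, and there are at most $S\lesssim1$ stages. Each takes time $\lesssim n+M$.
\end{proof}

\subsection{Updating a module}

After an update of $G$, the stages act from bottom to top. Stage $j$ deletes all spoiled edges from its hosts. It also \emph{evicts} each host node whose degree in $G_j$ exceeds $\Lambda\Delta$, by deleting all of its remaining host edges. By \eqref{eq:deg}, an evicted node leaves the state. The stage then applies to the tower the changes made by its clusters. These affect only higher levels, so (I1) and (I2) are restored.

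An elementary operation affects one edge per level, and we queue that edge for the stage on that level. By checking the anchors and the degrees of the ends of its queued edges, a stage finds all spoiled edges and all nodes to evict.

An \emph{input event} of a module is an elementary operation issued by an update of $G$ or by a lower module. The \emph{cost} of a module is the number of its input events, counted when its turn comes, plus the number of its own steps. Here an elementary operation counts as one step. The actual time is $\lesssim$ the cost. The output gains at most one edge per unit of cost.

No information flows down the tower. Once the updates, the random bits of all lower stages, and the hosts of stage $j$ are fixed, the deletions in those hosts are fixed too. So Lemma~\ref{lem:cluster} applies.

\begin{lemma}\label{lem:cost}
There is a $\Gamma=\sigma^{O(\rho)}$ with the following property. Fix the random bits of the lower modules, and a sequence of updates that starts when a module is built and causes $u$ input events for it. The expected cost of the module on this sequence is at most $\Gamma(u+n)$.
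\end{lemma}
\begin{proof}
Let $W_j$ be the quantity in Lemma~\ref{lem:cluster}(ii), summed over the hosts of stage $j$. Let $W$ be its sum over all stages of the module, and $W_{<r}$ its sum over those of rank less than $r$. A member has degree at most $\Delta$ when the module is built. So Lemma~\ref{lem:token} applies to the module with $N=u+W$.

We count the deletions in a stage $j$ of rank $r$. They have three sources.
\begin{enumerate}[(1)]
\item Each input event spoils at most one host edge of the stage.
\item Suppose that a lower stage $i$ of the module releases $z$ from a cluster $Z$, and that this spoils a host edge $xy$ of stage $j$. Until now both ends of the anchor have stayed in their original nodes on all levels up to $j$. So the image of the anchor in $G_i$ is an old edge at $z$, and distinct host edges give distinct old edges. The release thus spoils at most $\Delta$ edges, where $\Delta$ is the parameter of $Z$. Moreover $x$ or $y$ contains $Z$, so stage $i$ has rank less than $r$. In total this gives at most $W_{<r}$ deletions.
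\item An evicted node $x$ causes at most $\Delta$ deletions and has $\inc(x)>(\Lambda-1)\Delta$. By Lemma~\ref{lem:token}(b), evictions cause at most $2N/(\Lambda-1)$ deletions.
\end{enumerate}
Put $\theta=u+n+2\,\E N/(\Lambda-1)$. The rank of a stage is determined before its clusters draw their random bits. So Lemma~\ref{lem:cluster}(ii), summed over the stages of rank $r$, gives
\[
\theta+\E W_{<r+1}\le(1+\beta S)\,(\theta+\E W_{<r}).
\]
Stages have ranks $1,\dots,2\rho$. Therefore
\[
\E N\le\theta+\E W\le(1+\beta S)^{2\rho}\,\theta=\frac{\Lambda-1}{4}(u+n)+\frac{\E N}{2}.
\]
Since $N$ is bounded, $\E N\le\Lambda(u+n)$. Finally, each member $z$ undergoes at most two changes, each costing at most $2(\Delta+\inc(z))$ elementary operations. Stage $j$ thus issues at most $2W_j+8N$ of them, and the cost of the module is $\lesssim N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:batch}]
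Build one module on $G$. Given $U$, apply its updates at expected cost at most $\Gamma(k+n)$. The output then has at most $m^*+\Gamma(k+n)$ edges in expectation. Report a tree by Theorem~\ref{thm:report} and undo the updates. The expected time is $(n+k)K^{O(1)}$.
\end{proof}

\subsection{From one batch to an online sequence}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We stack $\rho$ modules, some of which may have no stages. Module $i$ has the budget
\[
m_i=(m^*+8\Gamma n)\,K^{\rho-i}.
\]
When its cost since it was built reaches $m_i$, we interrupt it and stop counting. We then discard modules $i,\dots,\rho$ and build them again on the current output of module $i-1$, or on $G$ if $i=1$. The output of module $i$ thus has at most $m^*+m_i\le2m_i$ edges. By Theorem~\ref{thm:report}, a report takes $nK^{O(1)}$ time. Since $m_0\ge n^2$, a rebuilding triggered by module $i$ takes time $\lesssim m_{i-1}=Km_i$ for every $i\ge1$, and we charge it to the cost just incurred. It remains to bound the total cost $C_i$ of module $i$ over the first $k$ updates.

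Fix the random bits of modules $1,\dots,i-1$. This fixes the input events of module $i$ and the times at which lower modules force it to be rebuilt. Consider one lifetime of module $i$, conditioned on everything before it. Let $C$ be its cost and $F$ the number of input events it receives. We claim that
\begin{equation}\label{eq:life}
\E C\le4\Gamma(\E F+n).
\end{equation}
Put $u^*=m_i/(2\Gamma)-n$. Take the updates from the start of the lifetime up to, but excluding, the next forced rebuilding, or up to the end. Consider their longest prefix that causes at most $u^*$ input events, say $u$ of them. By Lemma~\ref{lem:cost} and Markov's inequality, the module survives this prefix with probability at least $1/2$. If the prefix contains all of these updates, then $\E C\le\Gamma(u+n)$ and $\E F\ge u/2$. Otherwise a surviving module receives more than $u^*$ events. In that case $\E F\ge u^*/2$, while $C\le m_i=2\Gamma(u^*+n)$. This proves \eqref{eq:life}.

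In total, module $i$ receives at most $k+C_1+\dots+C_{i-1}$ input events. It has at most $1+(C_1+\dots+C_i)/(8\Gamma n)$ lifetimes. Put $\Sigma_i=n+k+\E[C_1+\dots+C_i]$. Summing \eqref{eq:life} over the lifetimes gives $\E C_i\le4\Gamma\Sigma_{i-1}+\Sigma_i/2$, and so $\Sigma_i\le10\Gamma\,\Sigma_{i-1}$. We conclude that
\[
\Sigma_\rho\le(10\Gamma)^\rho(n+k)=\sigma^{O(\rho^2)}(n+k)\le K^{O(1)}(n+k).\qedhere
\]
\end{proof}

\section{Dealing with deletions in a host}\label{sec:cluster}

We now prove Lemma~\ref{lem:cluster}. Fix a host $X$ and its deletion sequence. Pruning is deterministic, so the states are fixed as well, and there are at most $n^2$ of them. Deletions of edges outside the current state are ignored.

\subsection{Random routers}

Let $\mu$ be a large constant times $\log n$, and let $D$ be a large constant power of $\log n$. Put
\[
Q=\lfloor d/D\rfloor,\qquad s=\frac{D\,|E(X)|}{d\Delta}.
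\]
By \eqref{eq:deg}, both $D|A|/d$ and $D|B|/\Delta$ lie between $s$ and $s/\phi$. Moreover
\begin{equation}\label{eq:s}
s\ge\phi^2D,\qquad s\Delta\le D\,|V(X)|,\qquad Qs\Delta\le|E(X)|.
\end{equation}

Each vertex $v$ independently receives at most one of $Q$ \emph{colors}, getting each color with probability $Dw(v)/(d\Delta)$. So $v$ is colored with probability at most $w(v)/\Delta$, and a neighbor of $v$ has a given color with probability $D/w(v)$.

Next, each port of a vertex of color $c$ is independently declared \emph{open} with probability $1/2$. A port that is not open \emph{picks} a uniformly random edge among its edges that lead to color $c$, if there are any. For a state $X'$ we define:
\begin{itemize}
\item The \emph{router} of color $c$ consists of the vertices of color $c$ in $X'$, and the edges of $X'$ between them that are picked at both ends. Every simple path in a router is proper.
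\item An \emph{attachment} of $v$ to color $c$ is an edge $vr$ of $X'$ such that $r$ has color $c$ and the port of the edge at $r$ is open.
\end{itemize}
For the analysis only, list the edges at $v$ that are ever deleted, in order of deletion. Cut this list into \emph{bursts} of $\lfloor w(v)/D\rfloor$ edges, the last of which may be shorter.

\begin{lemma}\label{lem:random}
With high probability, the following hold for every state $X'$ and every color $c$.
\begin{enumerate}[(a)]
\item At most $4s/\phi$ vertices have color $c$, and at least $s/4$ of them lie in $A\cap V(X')$. Each vertex has at most $2D$ neighbors of color $c$ in $X$. Each port and each burst has at most $\mu$ edges that lead to color $c$.
\item Each vertex of $X'$ has at least $\phi D/4$ attachments to color $c$.
\item In the router of color $c$, at least $|Y|$ edges leave each set $Y$ of at most half of the vertices.
\end{enumerate}
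\end{lemma}
\begin{proof}
Parts (a) and (b) follow from \eqref{eq:deg}, \eqref{eq:s} and Chernoff bounds. Note that a port or a burst has at most one edge to color $c$ in expectation.

For (c), we first study the subgraph of $X'$ induced by color $c$. For a bipartite graph, let $\mathbf M$ be the $A\times B$ matrix with entry $(\deg a\cdot\deg b)^{-1/2}$ for each edge $ab$ and zero elsewhere. Let $\lambda$ be the square of its second singular value. That singular value is the second eigenvalue of the normalized adjacency matrix. As $X'$ has conductance at least $\phi$, Cheeger's inequality gives $\lambda\le1-\phi^2/2$.

Put $\varepsilon=\phi^2/100$, and keep each vertex of $B$ with probability $p=D/\Delta$. By \eqref{eq:deg}, each column $x_b$ of $\mathbf M$ has $\|x_b\|^2\le1/(\phi\Delta)=p/(\phi D)$. The matrix $\mathbf S=\sum_{b\text{ kept}}x_bx_b^{\mathsf T}$ has expectation $p\,\mathbf M\mathbf M^{\mathsf T}$, of norm $p$. By Lemma~\ref{lem:matrix}, with high probability its second eigenvalue is at most $p(\lambda+\varepsilon)$. Also with high probability, every vertex of $A$ keeps at least a fraction $(1-\varepsilon)p$ of its degree.

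The matrix $\mathbf M\mathbf M^{\mathsf T}$ of the sampled graph is then obtained from $\mathbf S$ by multiplying on both sides with a diagonal matrix of norm at most $((1-\varepsilon)p)^{-1/2}$. So the new value of $\lambda$ is at most $(\lambda+\varepsilon)/(1-\varepsilon)\le\lambda+3\varepsilon$. Now repeat the argument with the sides exchanged and $p=D/d$. The subgraph induced by color $c$ therefore has $\lambda\le1-\phi^2/4$ and minimum degree at least $\phi D/2$. By the easy direction of Cheeger's inequality, its conductance is at least $\phi^2/16$. So a set $Y$ as in (c) has $f\ge\phi^3D|Y|/32$ outgoing edges in this subgraph.

Fix such a coloring, also satisfying (a), and consider the picks. A port with $t$ edges in a given subset of these $f$ edges picks one of them with probability at least $t/(2\mu)$. Apply a Chernoff bound first to the ports on side $A$ and then to those on side $B$. Except with probability $\exp(-\Omega(f/\mu^2))$, at least $f/(4\mu)$ of the edges are picked on side $A$, and at least $f/(16\mu^2)$ of those are also picked on side $B$. For large $D$, the ratio $f/\mu^2$ exceeds any constant multiple of $|Y|\log n$. A union bound over $Y$ finishes the proof.
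\end{proof}

From now on we assume these properties.

\paragraph{Using a router.}
To \emph{activate} a color, we compute its router in the current state, in time $\lesssim s\Delta$. With all weights equal to $2D$, the router is $1/(2D)$-expanding. We will \emph{remove} vertices from it by deleting their edges. We run Lemma~\ref{lem:SW}(b) on the router, call the unpruned part the \emph{core}, and maintain Lemma~\ref{lem:oracle} on the core.

After $t$ removals, $O(tD)$ vertices are outside the core. They include the removed ones, which are isolated. Put $\tau=c_2\phi s/D$ for a small constant $c_2$. For $t\le\tau$, Lemma~\ref{lem:SW}(b) applies and at most $\phi s/128$ vertices are outside the core. When more than $\tau$ removals are requested, the router is \emph{exhausted} and is not used again. Maintaining it takes time $\lesssim s$ in total. The core has diameter $O(D\log n)$. So there is an $\ell\lesssim1$ such that any two core vertices can be joined, in time $\lesssim1$, by a simple path in the core with at most $\ell$ vertices.

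A vertex of the current state is \emph{free} if it has at least $6\mu$ attachments that end in the core.

\begin{lemma}\label{lem:free}
After $t\le\tau$ removals, at most $\min\{O(tD/\phi),\,s/8\}$ vertices of any one color in the current state are not free. In particular, at least $s/8$ vertices of each color are free.
\end{lemma}
\begin{proof}
Suppose that $y$ router vertices lie outside the core. A vertex that is not free has at least $\phi D/4-6\mu\ge\phi D/8$ neighbors among them. Each of them has at most $2D$ neighbors of a given color. So at most $16y/\phi$ vertices of that color are not free. The last claim follows from Lemma~\ref{lem:random}(a).
\end{proof}

\subsection{The self-repairing path}

Let $g\lesssim1$ be a number fixed below. We designate six \emph{spare} colors and $q=\lfloor(Q-6)/(g+1)\rfloor$ \emph{terminal} colors. Each terminal color also gets $g$ \emph{helper} colors of its own. The vertices of terminal colors are called \emph{terminals}. We list them color by color, in an independent uniformly random order within each color.

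The \emph{spine} consists of a subsequence of this list, in which two consecutive terminals are either joined by a path, called a \emph{connector}, or separated by a \emph{gap}.

To \emph{close} a gap whose ends $x,y$ are free, choose attachments $xr$ and $yr'$ into the core with $r\ne r'$. Each is chosen uniformly among those that avoid the port of the other spine edge at its terminal, if there is such an edge. Each choice has at least $6\mu-\mu-1\ge4\mu$ options. Join $r$ to $r'$ by a short path in the core, and remove the vertices of this path from the router. The attachments use open ports at $r$ and $r'$, and router edges do not. Hence a spine without gaps is a proper path.

\subsubsection*{Construction}

Initially all terminals are on the spine, with gaps between them. For each terminal color, we close the gaps that immediately precede its terminals. To do so, activate its helper colors one after another. With each router, scan the remaining gaps once and close those whose ends are free, stopping if the router is exhausted.

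Suppose that a router closes $y$ gaps. If it is exhausted, then $y\ge\tau/\ell\gtrsim s$, out of at most $4s/\phi$ gaps. Otherwise each remaining gap has an end that is not free, and by Lemma~\ref{lem:free} only $O(y\ell D/\phi)$ gaps remain. In both cases the router closes a fraction $\gtrsim1$ of the gaps. So some $g\lesssim1$ suffices.

The members are the vertices of the spine, in order, followed by the vertices of the spare colors. By \eqref{eq:s}, the time is $\lesssim|E(X)|$. Each color occurs on both sides, and $q\ge\sqrt K$ because $q\gtrsim d\ge K$. There are at least $qs/4\gtrsim|A|$ terminals in $A$. This proves Lemma~\ref{lem:cluster}(i).

\subsubsection*{Update algorithm}

From now on at most one router is active. Initially there is none. To \emph{drop} a terminal is to release it together with the inner vertices of its connectors. After a deletion we update the state and handle the following events, which we call \emph{hits}.
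\begin{itemize}
\item \emph{The deleted edge lies on a connector or in the active router.} In the first case, release the inner vertices of the connector. Otherwise remove one end of the edge from the router.
\item \emph{A member is pruned from the host.} If it is a terminal of the spine, drop it. If it is an inner vertex of a connector, release all inner vertices of that connector. Otherwise release it, and remove it from the active router if it belongs there.
\end{itemize}
Then, as long as the spine has a gap, we perform one of the following two steps.
\begin{enumerate}[(1)]
\item \emph{Activation}, if there is no active router or it is exhausted. Release the members of the old router that are off the spine. Let $c$ be the color of the first terminal of the spine. Take all terminals of color $c$ off the spine, and release the inner vertices of their connectors. These vertices of color $c$ remain members but no longer count as terminals. Activate $c$. Remove from its router, in the order of the initial list, all vertices that are no longer members.
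\item \emph{Repair}, otherwise. Take a gap. While it has an end that is not free, drop that end, which we call \emph{skipping} it. The gap widens, and it disappears if it reaches an end of the spine. If it is still there once both ends are free, close it, and move the inner vertices of the new connector to their place in the list.
\end{enumerate}
Whenever a repair takes place, the core lies in the current state and consists of members off the spine. The list always contains the spine in order. Each member is moved at most once and released at most once.

A hit creates at most one gap. An activation creates none, since it removes a prefix of the spine. A repair eliminates at least one. So after $H$ hits there have been at most $H$ repairs.

\subsubsection*{Total running time}

\begin{lemma}\label{lem:hits}
The number $H$ of hits during the first $i$ deletions satisfies $\E H\lesssim i/\Delta$.
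\end{lemma}
\begin{proof}
The pruned vertices form a fixed set of weight $O(i/\phi)$, and all members are colored. So the expected number of pruned members is $O(i/(\phi\Delta))$.

Next consider edges of routers and of the initial spine. The ends of such an edge have the same color, or one has a helper color and the other has one of two terminal colors determined by it. This allows $O(Q)$ pairs of colors. A fixed edge gets such a pair with probability $O(QD^2/(d\Delta))=O(D/\Delta)$. These edges thus cause $O(iD/\Delta)$ hits in expectation.

The remaining hits are deletions of attachments chosen in repairs. Call an attachment chosen for a terminal $x$ \emph{early} if it lies in the burst that contains the next edge to be deleted at $x$. Given the past, this has probability at most $\mu/(4\mu)=1/4$. Each of the at most $H$ repairs chooses at most two attachments. So the expected number of early attachments is at most $\E H/2$.

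If any other attachment of $x$ is hit, then a burst of full size at $x$ was completed while that attachment was on the spine. At any time, $x$ has at most two attachments on the spine. So if $i_x$ of the deletions are incident to $x$, there are at most $4Di_x/w(x)$ such hits at $x$. There are none unless $x$ is colored, which has probability at most $w(x)/\Delta$. Their expected total is therefore at most $8Di/\Delta$.

Altogether $\E H\le\E H/2+O(iD/(\phi\Delta))$. Since $H$ is bounded, the lemma follows.
\end{proof}

A skipped terminal is missing from a later router. This may make more terminals non-free and cause more skips. The random order prevents such a cascade.

\begin{lemma}\label{lem:skips}
With high probability, at all times the number $\kappa$ of skipped terminals and the number $H$ of hits satisfy $\kappa\lesssim H$.
\end{lemma}
\begin{proof}
Fix the colors, the open ports and the picks. A \emph{position} is an index into the initial list of terminals. The color of each position is now fixed. The \emph{transcript} of an execution up to some time records, in chronological order:
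\begin{itemize}
\item for each hit, the position of the dropped terminal or the vertex removed from the active router, if there is one;
\item for each repair, the index of the current state, the active color and the index of the state in which it was activated, the positions of the ends of the gap, the numbers of terminals skipped on either side, and the vertices of the new connector.
\end{itemize}
There are $n^{O(\ell H)}$ transcripts with $H$ hits.

The transcript determines which positions are skipped. Indeed, at a repair the terminals of the spine occupy exactly those positions of colors later than the active one that have not yet been dropped.

Now consider a repair with active color $c$. Its core is a deterministic function of the router and the sequence of removals. The removals made at activation are the skipped terminals of color $c$ that lay in the state at that time. All other removals appear in the transcript. So the core is determined by the transcript and the order of color $c$. The repair skips only positions of later colors. Therefore, for each skipped position, the transcript and the orders of \emph{earlier} colors determine the set $F$ of free vertices of its color. In an actual execution $|F|\ge s/8$ by Lemma~\ref{lem:free}, and the vertex in that position lies outside $F$.

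Fix a transcript with $\kappa$ skips and reveal the orders color by color. If some set $F$ has fewer than $s/8$ elements, the transcript does not occur. Otherwise, in a color with $\kappa'$ skipped positions, first reveal $\min\{\kappa',\lceil s/16\rceil\}\ge\phi\kappa'/64$ of these positions one at a time. Before each of these steps, fewer than $s/16$ vertices of the color have been placed. So the revealed vertex lies in its set $F$ with probability at least $(s/16)/(4s/\phi)=\phi/64$.

Hence the probability that the orders admit an execution with this transcript is at most $\exp(-\phi^2\kappa/4096)$. A union bound over all transcripts with $H\ge1$ gives $\kappa=O(\ell H\phi^{-2}\log n)$ with high probability. If $H=0$, there are no skips.
\end{proof}

At most $\kappa+H+\ell H$ removals are requested in total. Every activated router except the last received more than $\tau\gtrsim s$ of them. So the number of activations is $\lesssim1+H/s$.

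A hit, a skip or a repair causes $O(\ell)$ changes and takes time $\lesssim\Delta$, including the tests for freeness. An activation causes $\lesssim s$ changes and takes time $\lesssim s\Delta$, including all later maintenance of its router. Pruning the host takes time $\lesssim i$. The time plus $\Delta$ times the number of changes is therefore
\[
\lesssim i+\Delta(H+s).
\]
By Lemma~\ref{lem:hits} and \eqref{eq:s}, its expectation is $\lesssim i+|V(X)|$. Finally, retirement releases at most $4Qs/\phi\lesssim|E(X)|/\Delta$ members, and it happens only when $i\gtrsim|E(X)|$. This proves Lemma~\ref{lem:cluster}(ii).

\subsubsection*{Traversing a cluster}

Between deletions the spine has no gaps, so it is a proper path, possibly empty. All vertices of spare colors in the current state are members off the spine. By Lemma~\ref{lem:random}, each spare router is connected and every member has an attachment to it. So the members induce a connected graph with at least two vertices.

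Given $a$ and $b$, delete them from a copy of the spine. At most three nonempty pieces remain. Consider the sequence consisting of $a$, these pieces in order, and $b$. It has at most four junctions. Assign to each junction its own spare color, different from the colors of $a$ and $b$.

At each junction, choose attachments of its two ends to distinct vertices of the assigned router. At each end, avoid the one port that is forbidden or already in use. This is possible because $\phi D/4>\mu+1$. Join the two router vertices by breadth first search in the router. The result is a proper path from $a$ to $b$ that avoids the forbidden ports.

Let $I$ consist of $a$, $b$ and all members off the spine. All other members appear on the path in list order. A member off the spine has a spare color or the active color, so $|I|\le2+28s/\phi$. By \eqref{eq:s}, both $\Delta|I|$ and the running time are $\lesssim|V(X)|$. This proves part (iii) and completes the proof of Lemma~\ref{lem:cluster}. \qed

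\end{document}
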